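\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[equation]{Setup}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\DD}{\mathbf D}
\newcommand{\Aone}{\mathbf A^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Hh}{\mathrm H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spf}{Spf}
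\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\dist}{dist}

\title[Local Galois groups in geometric fundamental groups]{Local Galois groups in the fundamental groups of smooth proper rigid-analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $\ge 2$, we exhibit an aspherical smooth proper rigid-analytic space over $\mathbf C_p$ whose \'etale fundamental group contains the absolute Galois group of $\overline{\FF}_p((t))$ as a normal subgroup with an explicit quotient. No open subgroup of this fundamental group is the profinite completion of a finitely generated group. We prove that it is nevertheless finitely presented; for general smooth proper spaces this remains open. As an application of $p$-adic Poincar\'e duality, we obtain an analog of local Tate duality for certain nonabelian groups of automorphisms of local function fields.
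\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $C$ be a complete algebraically closed nonarchimedean extension of $\QQ_p$ and let $X$ be a connected smooth proper rigid-analytic space over $C$. The \'etale cohomology of $X$ resembles that of a compact complex manifold, even with $p$-torsion coefficients. It is finite by \cite{Sch13}, and it satisfies Poincar\'e duality by \cite{Zav25,Man22,LRZ24}.

Much less is known about $\pi_1(X)$. Achinger, H\"ubner, Lara and Stix \cite{AHLS26} record the expectation, a question which they learned from Zavyalov, that this group is finitely generated and perhaps finitely presented. They prove finite generation for its tame quotient, so the difficulty lies in wild ramification. In the familiar examples (algebraic varieties, abeloid varieties, Hopf manifolds), wild covers bring no surprises, because $\pi_1(X)$ is the profinite completion of the fundamental group of a complex analog of $X$.

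Our main result shows that, in general, the wild part of $\pi_1(X)$ can be arithmetic in nature, although the ground field is algebraically closed:

\begin{theorem}\label{main}
Let $d\ge 2$. There are a connected, aspherical, smooth and proper rigid-analytic space $X$ of dimension $d$ over $C$, a central division algebra $D$ of degree $d$ over $\QQ_p$, and an exact sequence
\[
1\to \Gal_{\overline{\FF}_p((t))}\to \pi_1(X)\to \bigl(\Lambda\times \SL_1(D)\bigr)\rtimes\widehat{\ZZ}\to 1,
\]
where $\Lambda\cong\ZZ_p^{d-1}\times\prod_{\ell\ne p}\ZZ_\ell^{2d-2}$.
\end{theorem}

By the theory of the field of norms \cite{Win83}, the group on the left is isomorphic to $\Gal(\overline{\QQ}_p/\QQ_p^{\mathrm{ab}})$. The closest earlier result is due to Weinstein \cite{Wei17}, who, following a suggestion of Scholze, realized $\Gal_{\QQ_p}$ as the fundamental group of a diamond over $C$. That diamond is not a rigid-analytic space. Theorem~\ref{main} shows that local Galois theory is already visible on smooth proper rigid-analytic surfaces.

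It follows that the primes $p$ and $\ell\neq p$ behave very differently on $X$:

\begin{corollary}\label{maincor}
The space $X$ has the following properties.
\begin{enumerate}
\item The group $\pi_1(X)$ is prosolvable, and none of its open subgroups is the profinite completion of a finitely generated group.
\item For $\ell\ne p$, every continuous representation $\pi_1(X)\to\GL_r(\QQ_\ell)$ has solvable image. On the other hand, there is a continuous homomorphism $\pi_1(X)\to D^\times/\QQ_p^\times$ with open image.
\item For $\ell\ne p$, every connected finite \'etale cover $X'\to X$ satisfies $\dim \Hh^1(X',\FF_\ell)\le 2d+1$. On the other hand, there are connected finite \'etale covers $X_n\to X$, with $X_n\to X_1$ cyclic of degree $n$, and a constant $c$ such that
\[
\dim \Hh^1(X_n,\FF_p)\ge d(d-1)\,n-c .
\]
\end{enumerate}
\end{corollary}

In particular, no finite \'etale cover of $X$ has the profinite fundamental group of a compact complex manifold. For smooth projective varieties in characteristic $p$, a phenomenon like (1) was found, by a different mechanism, in \cite{ESS23}. Part (3) may be compared with the mod $p$ homology growth of the aspherical manifolds in \cite{AOS21}.

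Thus Zavyalov's question cannot be answered by a comparison with complex geometry. Since $\Gal_{\overline{\FF}_p((t))}$ is not finitely generated, $X$ is also a natural candidate for a counterexample. We show that it is not one:

\begin{theorem}\label{mainfp}
The profinite group $\pi_1(X)$ of Theorem~\ref{main} is finitely presented.
\end{theorem}

We do not settle the question for arbitrary smooth proper spaces. Remark~\ref{limits} explains where our argument stops.

\subsection{Duality for automorphism groups of local fields}

The extension in Theorem~\ref{main} can be described without any geometry. Put $q=p^{d(d-1)}$ and $F=\FF_q((t))$. The algebra $D$ embeds into the endomorphism algebra of a one-dimensional formal group of height $d(d-1)$ over $\FF_q$, which is specified in \S\ref{uniformization}. Hence
\[
U=\{u\in\SL_1(D)\mid u\equiv 1 \bmod p\}
\]
acts faithfully on $F$ by substitutions. Let $\Gamma_U$ be the group of automorphisms of $F^{\mathrm{sep}}$ that extend an element of $U$. It is an extension of $U$ by $\Gal_F$.

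\begin{theorem}\label{mainduality}
\leavevmode
\begin{enumerate}
\item There is an isomorphism $\pi_1(X_1)\cong\Lambda\rtimes\Gamma_U$. With the resulting topology, $\Gamma_U$ is a finitely presented profinite group.
\item For every finite $\FF_p[[\Gamma_U]]$-module $L$, the groups $\Hh^i(\Gamma_U,L)$ are finite, and the cup product
\[
\Hh^i(\Gamma_U,L)\times \Hh^{d+1-i}(\Gamma_U,L^\vee)\to \Hh^{d+1}(\Gamma_U,\FF_p)\cong\FF_p
\]
is a perfect pairing.
\end{enumerate}
\end{theorem}

If one replaces $U$ by the unit group of a $p$-adic field, acting through its Lubin--Tate group, then $\Gamma_U$ becomes the absolute Galois group of that field \cite{Win83}. Theorem~\ref{mainduality} is therefore a nonabelian counterpart of local Tate duality. For $d=2$, it produces a Poincar\'e duality group of dimension $3$ at $p$.

We now explain the main ideas. Let $V\subset C$ be a $\QQ_p$-subspace of dimension $d-1$, let $\varpi$ be a uniformizer of $\QQ_p$, and consider the diamond
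\[
Y=(\Aone\smallsetminus V)/(V\rtimes\varpi^{\ZZ}).
\]
It is not a rigid-analytic space, since $V$ is not discrete. We repair this by letting the same group act on an inverse limit of ordinary abelian varieties and taking the diagonal quotient $X$. This construction is modeled on Smale's solenoid \cite{Sma67} and on Inoue's complex surfaces \cite{Ino74}. The fibers of $X\to Y$ contribute only $\Lambda$ to the fundamental group.

Next, $\Aone/V$ classifies extensions of vector bundles on the Fargues--Fontaine curve. Trivializing the middle term presents $Y$ as a quotient of a punctured perfectoid disk. For $d=2$, this presentation is due to Fargues and Scholze \cite[Ex.~II.3.12]{FS21}. The Galois group of $F$ then appears through Drinfeld's lemma, as in \cite{Wei17}. Finally, we apply Poincar\'e duality and a uniform version of Scholze's finiteness argument on $X$ to study $\Gamma_U$.

\subsection*{Organization of the paper}
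Section~\ref{prelim} collects the results on diamonds and on the Fargues--Fontaine curve that we use. Section~\ref{spaces} constructs $X$. Section~\ref{pione} computes $\pi_1(X)$ and proves Corollary~\ref{maincor}. Section~\ref{finiteness} treats duality and finite presentation.

\subsection*{Notation and conventions}
We write $\Gal_K$ for the absolute Galois group of a field $K$ and $k=\overline{\FF}_p\subset\cO_{C^\flat}$. We fix $p^\flat\in\cO_{C^\flat}$ with $|p^\flat|=|p|$, so that $\cO^+/p=\cO^{\flat+}/p^\flat$. For rational $\eta>0$, the symbol $p^\eta$ denotes an element of absolute value $|p|^\eta$. Local systems have finite stalks, and quotients are formed in v-sheaves. Finite generation and finite presentation of profinite groups are meant topologically. Throughout, $d\ge2$ is fixed and $h=d-1$.

\section{Preliminaries}\label{prelim}

\subsection{Diamonds}\label{diamonds}

We identify a smooth rigid-analytic space over $C$ with its diamond. This identification is fully faithful \cite[Prop.~10.2.3]{SW20} and preserves \'etale sites \cite[Lem.~15.6]{Sch17}. Finite \'etale covers and the cohomology of local systems satisfy v-descent \cite[Prop.~9.7, 14.7, 14.8]{Sch17}. Both turn cofiltered limits of spatial diamonds into colimits \cite[Prop.~11.23, 14.9]{Sch17}.

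A connected spatial diamond $S$ is \emph{aspherical} if $\Hh^i(\pi_1(S),L)\to\Hh^i(S,L)$ is an isomorphism for all $i$ and all local systems $L$. Equivalently, its universal profinite \'etale cover has no higher $\FF_\ell$-cohomology for any prime $\ell$.

Let $S'\to S$ be a connected profinite \'etale cover. By the above, $\pi_1(S')$ is the corresponding closed subgroup of $\pi_1(S)$, and $S'$ is aspherical if and only if $S$ is. If $S'\to S$ is a torsor under a profinite group $G$, there is an exact sequence
\begin{equation}\label{torsor}
1\to\pi_1(S')\to\pi_1(S)\to G\to1.
\end{equation}

\subsection{The Fargues--Fontaine curve}

For a perfectoid space $S$ over $C^\flat$, let $\mathrm{FF}_S$ be the relative Fargues--Fontaine curve for $\QQ_p$. The untilt of $S$ over $C$ is a Cartier divisor $i\colon S^\sharp\to\mathrm{FF}_S$.

\begin{theorem}[{\cite{FF18}, \cite[\S II.2, \S III.4]{FS21}, \cite{SW13}}]\label{FF}
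\leavevmode
\begin{enumerate}
\item If $S$ is a geometric point, every vector bundle on $\mathrm{FF}_S$ is a direct sum of the stable bundles $\cO(a/r)$, of rank $r$ and degree $a$ with $(a,r)=1$. The bundle $\cO(\lambda)$ has a nonzero section if and only if $\lambda\ge0$. Tensor products of semistable bundles are semistable.
\item Vector bundles on $\mathrm{FF}_S$ satisfy v-descent in $S$. The v-sheafification of $S\mapsto\mathrm R\Gamma(\mathrm{FF}_S,\cO)$ is $\underline{\QQ_p}$, placed in degree $0$.
\item The ring $\End\cO(a/r)$ is a central division algebra of degree $r$ over $\QQ_p$. If a bundle on $\mathrm{FF}_S$ is isomorphic to $\cO(a/r)$ at all geometric points, then its isomorphisms with $\cO(a/r)$ form a torsor over $S$ under the unit group of this algebra.
\item Let $G$ be a one-dimensional formal group of height $r$ over $k$, with coordinate $t$. Then $S\mapsto\Hh^0(\mathrm{FF}_S,\cO(1/r))$ is represented by the base change of the universal cover $\varprojlim_pG=\Spd k[[t]]$, compatibly with an isomorphism $\End\cO(1/r)\cong\End(G)[1/p]$.
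\end{enumerate}
\end{theorem}

\subsection{Drinfeld's lemma}\label{drinfeldsec}

Let $F=\FF_q((t))$, where for the moment $q$ is any power of $p$. Then
\[
\DD_F^*=\Spd F\times_{\Spd\FF_q}\Spd C^\flat
\]
is the perfection of the punctured open unit disk over $C^\flat$. Let $\varphi_F$ and $\varphi_C$ be the $q$-Frobenius maps of the two factors. The quotient $Z_F=\DD_F^*/\varphi_F^{\ZZ}$ is a connected qcqs perfectoid space.

A finite separable extension $F'/F$ gives the finite \'etale cover
\[
(\Spd F'\times_{\Spd\FF_q}\Spd C^\flat)/(q\text{-Frobenius of }F')\to Z_F ,
\]
whose source is isomorphic to $Z_{F'}$. The unramified extension $F_n=\FF_{q^n}((t))$ gives the cover $\DD^*_F/\varphi_F^{n\ZZ}$.

\begin{proposition}\label{drinfeld}
This construction induces an isomorphism $\pi_1(Z_F)\cong\Gal_F$. Moreover, $Z_F$ is aspherical.
\end{proposition}

\begin{proof}
The composition $\varphi_F\varphi_C$ is a power of the absolute Frobenius, which acts trivially on \'etale sheaves. So $Z_F$ has the same \'etale topos as $\DD_F^*/\varphi_C^{\ZZ}$, which is the perfection of the Fargues--Fontaine curve for the local field $F$. The first claim is now the geometric simple connectivity of that curve; see \cite{Wei17} or \cite[Lecture~16]{SW20}.

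For the second claim, every connected finite \'etale cover of $Z_F$ has the form $Z_{F'}$. It thus suffices to show, for every $F$, that each class in $\Hh^i(Z_F,\FF_\ell)$ with $i>0$ dies on a finite \'etale cover.

Suppose that $\ell=p$, and let $R$ be the ring of functions on the unperfected punctured disk. This disk has no higher coherent cohomology, and $\varphi_C-1\colon R\to R$ is surjective with kernel $F$ by \cite[Prop.~II.2.5]{FS21}. The Artin--Schreier sequence therefore gives
\[
\mathrm R\Gamma(Z_F,\FF_p)=[F\xrightarrow{x^p-x}F]=\mathrm R\Gamma(\Gal_F,\FF_p),
\]
and the claim follows.

Suppose that $\ell\ne p$. Then $\Hh^*(\DD^*_F,\FF_\ell)$ is spanned by $1$ and the Kummer class of $t$. Consider the Hochschild--Serre spectral sequence for $\DD^*_F\to Z_F$. Adjoining $t^{1/\ell}$ kills the terms coming from the Kummer class. A further unramified extension of degree $\ell$ kills the remaining term $\Hh^1(\ZZ,\FF_\ell)$.
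\end{proof}

\section{Construction of the spaces}\label{spaces}

In this section, we construct $X$ and reduce the study of its \'etale topology to that of the diamond $Y$.

\subsection{The construction}

\begin{setup}
By Deuring's theorem, there is an elliptic curve over $\FF_p$ whose Frobenius has trace $1$. It is ordinary. Let $\mathfrak E$ be the base change to $\cO_C$ of its canonical lift. The Verschiebung lifts to an endomorphism $\nu$ of $\mathfrak E$ \cite[Appendix]{Mes72}. This endomorphism is finite \'etale and has characteristic polynomial $x^2-x+p$. Let $\varpi\in\ZZ_p$ be the root of valuation $1$. The other root is $1-\varpi$.

Let $\mathfrak A$ be the $p$-adic completion of $\mathfrak E^h$ and let $A$ be its generic fiber. The full Tate module of $A$ splits $\nu$-equivariantly as $T\oplus\Lambda$. Here $T\cong\ZZ_p^h$ is the $\varpi$-eigenspace in $T_pA$, and
\[
\Lambda\cong\ZZ_p^h\times\prod_{\ell\ne p}\ZZ_\ell^{2h}.
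\]
The map $\nu$ is invertible on $\Lambda$ and acts trivially on $\Lambda/p\Lambda$.

Let $\widehat A=\varprojlim_N A$ be the limit along all multiplication maps. It is a $(T\oplus\Lambda)$-torsor over $A$. Both $p$ and $\nu$ are invertible on $\widehat A$, so $V=T[1/p]$ acts on $\widehat A$ by translations. Since $\nu^j(T\oplus\Lambda)=p^jT\oplus\Lambda$, we have
\[
\widetilde A:=\widehat A/\Lambda=\varprojlim_\nu A .
\]
Finally, we fix a $\QQ_p$-linear embedding $V\subset C$ with $T\subset\cO_C$, and we put $W=\Aone\smallsetminus V$. This is a connected open subspace of the analytic affine line over $C$.
\end{setup}

\begin{construction}
The group $B=V\rtimes\nu^{\ZZ}$ acts on $\widehat A\times W$ by
\[
v\cdot(a,z)=(a+v,z+v),\qquad \nu\cdot(a,z)=(\nu a,\varpi z).
\]
It normalizes the translation action of $\Lambda$ on the first factor. It acts freely on $W$, because the fixed point of $z\mapsto\varpi^jz+v$ lies in $V$ for $j\neq0$. We define
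\[
X=(\widetilde A\times W)/B,\qquad \widehat X=(\widehat A\times W)/B,\qquad Y=W/B .
\]
These come with maps $\widehat X\to X\to Y$.
\end{construction}

\begin{proposition}\label{rigid}
The v-sheaf $X$ is a smooth proper rigid-analytic space of dimension $d$ over $C$. The v-sheaf $N=(\widetilde A\times W)/V$ is also rigid-analytic, and $N\to X$ is a topological covering with group $\ZZ$.
\end{proposition}

\begin{proof}
\textit{Step 1. The quotient $M=(\widetilde A\times\Aone)/T$ is an $\Aone$-bundle over $A$.}
Let $\Spf R\subset\mathfrak A$ be an affine open with generic fiber $S$, and let $\Spf R_j$ be its preimage under $\nu^j$. Since $\nu$ is \'etale on the formal model, $R\to R_j$ is finite \'etale and Galois with group $T/p^jT$. Let $R_\infty$ be the $p$-adic completion of $\varinjlim R_j$.

The inclusion $T\subset\cO_C$ defines a $1$-cocycle $T/p^jT\to R_j/p^j$. By Galois descent, it is the coboundary of some $s_j\in R_j/p^j$, which is unique up to $R/p^j$. We can therefore choose the $s_j$ compatibly. Their limit $s\in R_\infty$ is a function on $\widetilde S=S\times_A\widetilde A$ satisfying
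\[
s(a+\tau)=s(a)+\tau\qquad(\tau\in T).
\]
The automorphism $(a,z)\mapsto(a,z-s(a))$ of $\widetilde S\times\Aone$ turns the diagonal action of $T$ into the action on the first factor. Hence $(\widetilde S\times\Aone)/T\cong S\times\Aone$. Two choices of $s$ differ by an element of $R$, so these charts are glued along translations. In particular, $M$ is smooth and partially proper of dimension $d$.

\textit{Step 2. The quotient $N$ is rigid-analytic.}
Let $\delta(z)=\dist(z,V)$. This is a positive continuous function on the Berkovich space of $W$. It is $V$-invariant, and $\delta(\varpi z)=|p|\delta(z)$.

Since $T$ is open in $V$, there is $0<r<1$ such that $|v|>r$ for all $v\in V\smallsetminus T$. The locus $\{\delta<r\}\subset W$ is then the disjoint union of the translates of $\{0<\dist(z,T)<r\}$, indexed by $V/T$. It follows that the open part $N_r=\{\delta<r\}$ of $N$ is isomorphic to the partially proper open subspace $\{0<\dist(z,T)<r\}$ of $M$. Now $N$ is the increasing union of the $\nu^{-j}(N_r)\cong N_r$. So it is a smooth partially proper rigid-analytic space, and $\nu$ is an automorphism of it.

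\textit{Step 3. End of proof.}
The map $\delta$ from the Berkovich space of $N$ to $\mathbf R_{>0}$ is proper. Indeed, after applying a power of $\nu$, it is enough to consider the preimage of a compact interval in $(0,r)$. This preimage is closed in the compact disk bundle $\{|z|\le1\}\subset M$.

As $\nu$ multiplies $\delta$ by $|p|$, the action of $\nu^{\ZZ}$ is free, properly discontinuous and cocompact. Thus $X=N/\nu^{\ZZ}$ is smooth, compact, Hausdorff and without boundary. In other words, it is smooth and proper.
\end{proof}

\subsection{The fibration over $Y$}

\begin{lemma}\label{acyclic}
Pullback along $\widehat X\to Y$ induces an equivalence on finite \'etale covers and isomorphisms on the cohomology of local systems.
\end{lemma}

\begin{proof}
The base change of this map along the v-cover $W\to Y$ is the projection $\widehat A\times W\to W$. By v-descent, it suffices to prove both claims for $\widehat A\times S\to S$ with $S$ strictly totally disconnected. A connected component of $S$ is the limit of its clopen neighborhoods. By \S\ref{diamonds}, we may therefore assume that $S=\Spa(C',C'^+)$ with $C'$ algebraically closed.

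By GAGA and \cite[Th.~3.7.2]{Hub96}, the space $A\times S$ has the same finite \'etale covers and the same cohomology as the abelian variety $A_{C'}$. Every finite \'etale cover of $A_{C'}$, and every torsion cohomology class of positive degree, becomes trivial after pullback along a multiplication map. We conclude by passing to the limit.
\end{proof}

The $\ZZ$-torsor $W/V\to Y$ defines a homomorphism $\pi_1(Y)\to\widehat\ZZ$. We let $\pi_1(Y)$ act on $\Lambda$ through this homomorphism and $\nu$.

\begin{proposition}\label{semidirect}
The space $X$ is connected, and $\pi_1(X)\cong\Lambda\rtimes\pi_1(Y)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{acyclic}, $\widehat X$ is connected, and hence so is $X$. The profinite \'etale cover $\widehat X\to X$ is a torsor under the twisted form of $\Lambda$ given by the above action. So its geometric fiber is $\Lambda$, on which $\pi_1(X)$ acts transitively by affine maps whose linear part factors through $\pi_1(Y)$.

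The stabilizer of $0$ is $\pi_1(\widehat X)$, and it maps isomorphically onto $\pi_1(Y)$ by Lemma~\ref{acyclic}. Therefore $\pi_1(X)\to\pi_1(Y)$ is split surjective. Its kernel acts simply transitively on $\Lambda$ by translations, so it is equivariantly isomorphic to $\Lambda$.
\end{proof}

\section{The fundamental group}\label{pione}

\subsection{A second uniformization of $Y$}\label{uniformization}

From now on, $q=p^{hd}$ and $F=\FF_q((t))$. Let $G$ be the reduction to $\FF_q$ of a Lubin--Tate group for the uniformizer $\varpi$ of the unramified extension of $\QQ_p$ of degree $hd$. It has height $hd$, and $[\varpi](t)=t^q$. Every endomorphism of $G_k$ commutes with $\varpi\in\ZZ_p$ and is therefore defined over $\FF_q$.

Consequently, $\End(G)[1/p]^\times$ acts on $\Spd F$ over $\FF_q$, and hence on $\DD_F^*$. The element $\varpi$ acts as $\varphi_F$. Any compact subgroup lies in $\End(G)^\times$ and acts by automorphisms of $F$.

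We put $\cF=\cO(-1/d)$, $D=\End(\cF)$, and
\[
D_\varpi=\{g\in D^\times\mid \Nrd(g)\in\varpi^{\ZZ}\}.
\]
The following proposition is the key step.

\begin{proposition}\label{key}
There are an embedding of $\QQ_p$-algebras $D\subset\End(G)[1/p]$ and a map $\DD^*_F\to Y$ which is a torsor for the resulting action of $D_\varpi$. It identifies the cover $W/V$ of $Y$ with $\DD_F^*/\SL_1(D)$.
\end{proposition}

\begin{proof}
We will use the following consequence of Theorem~\ref{FF}(1). Over a geometric point, a bundle of rank $r$ and degree $-1$ without nonzero sections is isomorphic to $\cO(-1/r)$. Indeed, each of its stable summands has degree at most $-1$, so there is only one summand.

\textit{Step 1. We interpret $W/V$ as a space of extensions.}
Define a vector bundle $\cE$ by the exact sequence
\[
0\to\cE\to V\otimes_{\QQ_p}\cO\to i_*\cO_{S^\sharp}\to0,
\]
where the last map is induced by $V\subset C$. By Theorem~\ref{FF}(2), the sheafifications of $\Hh^0(\cE)$ and $\Hh^1(\cE)$ are $0$ and $\Aone/V$. In particular, $\cE\cong\cO(-1/h)$. Moreover, extensions
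\[
0\to\cE\to\cF'\to\cO\to0
\]
have no automorphisms and are classified by the v-sheaf $\Aone/V$. The subsheaf $W/V$ classifies those which are nonsplit at every geometric point.

Over a geometric point, the extension is nonsplit if and only if $\Hh^0(\cF')=0$. This holds if and only if $\cF'\cong\cF$.

Let $\mathcal P$ be the sheaf of exact sequences
\[
0\to\cE\xrightarrow{\alpha}\cF\xrightarrow{\beta}\cO\to0 .
\]
An element $(g,\lambda)\in D^\times\times\QQ_p^\times$ acts on it by $(\alpha,\beta)\mapsto(g\alpha,\lambda^{-1}\beta g^{-1})$. By Theorem~\ref{FF}(3), the map $\mathcal P\to W/V$ is a $D^\times$-torsor. The element $\lambda$ acts on extension classes as multiplication by $\lambda$. Hence $\mathcal P\to Y$ is a torsor under $D^\times\times\varpi^{\ZZ}$.

\textit{Step 2. A map $\alpha\colon\cE\to\cF$ which is nonzero at every geometric point is the inclusion of a subbundle.}
This can be checked over a geometric point. Let $I$ be the image of $\alpha$, let $r\le h$ be its rank, and let $I'$ be its saturation in $\cF$. Since $\cE$ is stable, $\deg I\ge-r/h$. Since $\cF$ is stable of negative slope, $\deg I'\le-1$. Thus
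\[
-r/h\le\deg I\le\deg I'\le-1 .
\]
This forces $r=h$ and $I=I'$.

\textit{Step 3. We describe $\mathcal P$.}
Let $\mathcal H^*$ be the sheaf of maps $\alpha$ as in Step~2. For such a map, the cokernel is the line bundle $\det\cF\otimes(\det\cE)^{-1}$. So giving $\beta$ amounts to giving an isomorphism $\det\cE\to\det\cF$. Both determinants are isomorphic to $\cO(-1)$. After fixing one isomorphism between them, Theorem~\ref{FF}(2) gives
\[
\mathcal P\cong\mathcal H^*\times\underline{\QQ_p^\times},\qquad (g,\lambda)\cdot(\alpha,x)=(g\alpha,\Nrd(g)\lambda x).
\]
The reduced norm is surjective, so $D^\times\times\varpi^{\ZZ}$ acts transitively on the second factor. The stabilizer of $1$ projects isomorphically onto $D_\varpi$. Therefore $\mathcal H^*\to Y$ is a $D_\varpi$-torsor. Likewise, $\mathcal H^*\to W/V$ is an $\SL_1(D)$-torsor.

\textit{Step 4. End of proof.}
The bundle $\cE^\vee\otimes\cF$ is semistable of rank $hd$ and degree $d-h=1$. It is thus isomorphic to $\cO(1/hd)$. By Theorem~\ref{FF}(4), its sheaf of fiberwise nonzero sections $\mathcal H^*$ is $\DD^*_F$. The action of $D$ on $\cE^\vee\otimes\cF$ gives the required embedding $D\subset\End(G)[1/p]$.
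\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
The space $X$ is connected, smooth and proper by Propositions~\ref{rigid} and~\ref{semidirect}.

The central element $\varpi$ lies in $D_\varpi$. By Proposition~\ref{key}, the map $Z_{F_n}=\DD_F^*/\varpi^{n\ZZ}\to Y$ is a torsor under $D_\varpi/\varpi^{n\ZZ}$. This group is profinite, being an extension of $\ZZ/dn\ZZ$ by $\SL_1(D)$. In particular, $Y$ is the quotient of a qcqs perfectoid space by a free action of a profinite group, so it is a spatial diamond.

Now \eqref{torsor} and Proposition~\ref{drinfeld} give exact sequences
\[
1\to\Gal_{F_n}\to\pi_1(Y)\to D_\varpi/\varpi^{n\ZZ}\to1 .
\]
The intersection of the groups $\Gal_{F_n}$ is the inertia group $I_F=\Gal_{k((t))}$. The limit of the quotients is an extension of $\widehat\ZZ$ by $\SL_1(D)$, which splits because $\widehat\ZZ$ is free. We obtain
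\[
1\to I_F\to\pi_1(Y)\to\SL_1(D)\rtimes\widehat\ZZ\to1 .
\]
By the last assertion of Proposition~\ref{key}, the action of $\pi_1(Y)$ on $\Lambda$ factors through this $\widehat\ZZ$. So Proposition~\ref{semidirect} shows that $I_F$ is normal in $\pi_1(X)$ and has the stated quotient.

Finally, $Y$ is aspherical because $Z_F$ is. Lemma~\ref{acyclic} then shows that $\widehat X$ is aspherical, and hence so is $X$.
\end{proof}

\begin{notation}\label{covers}
Recall that $U=\SL_1(D)\cap(1+p\cO_D)$. This is an open pro-$p$ subgroup of $\SL_1(D)$, normal in $D^\times$. Since $[p](t)\equiv0\bmod t^q$ and $q\ge4$, we have
\begin{equation}\label{congruence}
u(t)\equiv t \bmod t^4\qquad(u\in U).
\end{equation}
We put
\[
Y_n=\DD_F^*/(U\times\varpi^{n\ZZ})=Z_{F_n}/U,\qquad X_n=X\times_YY_n .
\]
These are connected finite \'etale Galois covers of $Y$ and $X$, and $X_n\to X_1$ is cyclic of degree $n$. We have $\pi_1(X_n)\cong\Lambda\rtimes\pi_1(Y_n)$ and an exact sequence
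\begin{equation}\label{Yn}
1\to\Gal_{F_n}\to\pi_1(Y_n)\to U\to1 .
\end{equation}
\end{notation}

\begin{lemma}\label{gammaU}
There is an isomorphism $\pi_1(Y_1)\cong\Gamma_U$ of extensions of $U$ by $\Gal_F$.
\end{lemma}

\begin{proof}
By Proposition~\ref{drinfeld}, the universal profinite \'etale cover of $Y_1$ is $\varprojlim Z_{F'}$, where $F'$ runs through the finite subextensions of $F^{\mathrm{sep}}/F$. The group $\Gamma_U$ acts on $F^{\mathrm{sep}}$ by $\FF_q$-linear isometries, and these commute with Frobenius. So it acts on this cover by deck transformations over $Y_1$. The resulting map $\Gamma_U\to\pi_1(Y_1)$ induces isomorphisms on the subgroup $\Gal_F$ and on the quotient $U$. It is therefore bijective.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Each of $I_F$ and $\SL_1(D)$ is an extension of a procyclic group by a characteristic pro-$p$ subgroup. So $\pi_1(X)$ has a normal series whose factors are two pro-$p$ groups, three procyclic groups, and $\Lambda$. In particular, it is prosolvable.

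(2) A pro-$p$ subquotient of a compact subgroup of $\GL_r(\QQ_\ell)$ is finite. Hence the image of an $\ell$-adic representation has a finite normal series with solvable factors. For the second claim, consider $\pi_1(X)\to D_\varpi/\varpi^{\ZZ}\to D^\times/\QQ_p^\times$. Its image contains that of $\SL_1(D)$, which is open.

(1) Suppose that an open subgroup of $\pi_1(X)$ is the profinite completion of a finitely generated group $\Delta$. Then all finite quotients of $\Delta$ are solvable. Let $\Delta'$ be the image of $\Delta$ in $D^\times/\QQ_p^\times\subset\GL_{d^2}(\QQ_p)$. It is dense in an open subgroup of $D^\times/\QQ_p^\times$, so it is not solvable.

On the other hand, $\Delta'\subset\GL_{d^2}(R)$ for some finitely generated subring $R\subset\QQ_p$. The maximal ideals $\mathfrak m$ of $R$ have finite residue fields and zero intersection. The image of $\Delta'$ in each $\GL_{d^2}(R/\mathfrak m)$ is solvable. By Zassenhaus's theorem, its derived length is bounded in terms of $d$ alone. Hence $\Delta'$ is solvable, which is a contradiction.

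(3) Intersect the above normal series with $\pi_1(X')$. The pro-$p$ factors contribute nothing to $\dim\Hh^1(X',\FF_\ell)$, the procyclic factors contribute at most $1$ each, and $\Lambda$ contributes at most $2h$. This gives the bound $2h+3=2d+1$.

For the lower bound, $\Hh^1(\pi_1(Y_n),\FF_p)$ injects into $\Hh^1(X_n,\FF_p)$. By \eqref{Yn} and Artin--Schreier theory, there is an exact sequence
\[
\Hh^1(\pi_1(Y_n),\FF_p)\to(F_n/\wp F_n)^U\to\Hh^2(U,\FF_p),\qquad \wp(x)=x^p-x .
\]
The last group is finite, since $U$ is a compact $p$-adic Lie group. Let $c$ be its dimension.

The map $a\mapsto a/t$ embeds $\FF_{q^n}$ into $F_n/\wp F_n$. By \eqref{congruence}, we have
\[
a/u(t)-a/t\in t\FF_{q^n}[[t]]\subset\wp F_n\qquad(u\in U),
\]
so these classes are $U$-invariant. The claim follows because $\dim_{\FF_p}\FF_{q^n}=d(d-1)n$.
\end{proof}

\section{Duality and finite presentation}\label{finiteness}

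So far, we have used local fields to study $X$. In this section, we go in the opposite direction and apply the cohomology theory of smooth proper spaces to $\Gamma_U=\pi_1(Y_1)$.

\subsection{Duality}

We use the following form of Poincar\'e duality. Let $S$ be a connected smooth proper rigid-analytic space of dimension $d$ over $C$, and let $L$ be an $\FF_p$-local system on it. Then the groups $\Hh^i(S,L)$ are finite, and
\[
\Hh^i(S,L)\times\Hh^{2d-i}(S,L^\vee)\to\Hh^{2d}(S,\FF_p)\cong\FF_p
\]
is a perfect pairing, under which finite \'etale pullback is adjoint to the trace \cite[Th.~1.2.1, Th.~1.2.4, Cor.~1.2.5]{LRZ24}. Here we have fixed a $p$-th root of unity to remove the Tate twist.

\begin{proof}[Proof of Theorem~\ref{mainduality}(2)]
For $j\ge0$, let $\Pi_j=p^j\Lambda\rtimes\Gamma_U$. This is an open subgroup of $\pi_1(X_1)$, so it is the fundamental group of an aspherical smooth proper space of dimension $d$. Inflate $L$ to $\Pi_j$. Then $\Hh^i(\Pi_j,L)$ is finite and dual to $\Hh^{2d-i}(\Pi_j,L^\vee)$, and restriction is adjoint to corestriction. The group $\Hh^i(\Gamma_U,L)$ is a retract of $\Hh^i(\Pi_0,L)$, so it is finite as well.

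The intersection of the $\Pi_j$ is an extension of $\Gamma_U$ by a group of order prime to $p$. Therefore inflation gives $\Hh^i(\Gamma_U,L)\cong\varinjlim_j\Hh^i(\Pi_j,L)$. Dualizing, we get
\begin{equation}\label{duallimit}
\Hh^i(\Gamma_U,L)^\vee\cong\varprojlim_j\Hh^{2d-i}(\Pi_j,L^\vee),
\end{equation}
where the limit is taken along corestriction.

We compute this limit with the Hochschild--Serre spectral sequences
\[
\Hh^a\bigl(\Gamma_U,\Hh^b(p^j\Lambda,\FF_p)\otimes L^\vee\bigr)\Longrightarrow\Hh^{a+b}(\Pi_j,L^\vee).
\]
All terms are finite, so we may pass to the limit. The pro-$p$ part of $\Lambda$ is $\ZZ_p^h$. Hence the corestriction $\Hh^b(p^{j+1}\Lambda,\FF_p)\to\Hh^b(p^j\Lambda,\FF_p)$ vanishes for $b\ne h$, and it is an isomorphism of one-dimensional spaces for $b=h$. The group $\Gamma_U$ acts trivially on these spaces, because $\nu$ acts trivially on $\Lambda/p\Lambda$.

Thus the edge maps identify the right side of \eqref{duallimit} with $\Hh^{2d-h-i}(\Gamma_U,L^\vee)$, and $2d-h=d+1$. Taking $i=0$ and $L=\FF_p$ gives $\Hh^{d+1}(\Gamma_U,\FF_p)\cong\FF_p$. The edge maps commute up to sign with cup products by classes inflated from $\Gamma_U$. So the duality we have found is, up to sign, the cup product pairing.
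\end{proof}

\subsection{A uniform finiteness theorem}

Finiteness of cohomology does not suffice for finite presentation. We need a bound that is linear in the dimension of the coefficients. We first determine the simple modules.

\begin{lemma}\label{tame}
The projection of $\Gal_F$ onto its tame quotient $\Gal_F^{\mathrm t}$ extends to a homomorphism $\Gamma_U\to\Gal_F^{\mathrm t}$ whose kernel $P$ is a pro-$p$ group. In particular, every simple $\FF_p[[\Gamma_U]]$-module is inflated from $\Gal^{\mathrm t}_F$.
\end{lemma}

\begin{proof}
For $e$ prime to $p$, the series $u(t)/t$ has a unique $e$-th root in $1+t\FF_q[[t]]$. We let $u\in U$ act on $\FF_{q^n}((t^{1/e}))$ trivially on constants and by
\[
t^{1/e}\mapsto t^{1/e}\,(u(t)/t)^{1/e}.
\]
This defines a continuous action of $U$ on the maximal tame extension of $F$, and it commutes with $\Gal_F^{\mathrm t}$. Hence the quotient of $\Gamma_U$ by wild inertia is $\Gal^{\mathrm t}_F\times U$, which proves the first claim. The second holds because a normal pro-$p$ subgroup acts trivially on a simple module in characteristic $p$.
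\end{proof}

We say that an $\cO_C$-module $M$ is \emph{$(r,\eta)$-small} if it has a submodule that is generated by $r$ elements and contains $p^\eta M$. An almost finitely generated module is, by definition, $(r,\eta)$-small for every $\eta>0$ and some $r=r(\eta)$.

\begin{lemma}\label{small}
\leavevmode
\begin{enumerate}
\item An extension of an $(r,\eta)$-small module by an $(r',\eta')$-small module is $(r+r',\eta+\eta')$-small.
\item A subquotient of an $(r,\eta)$-small module is $(r,2\eta)$-small.
\item If $(\cO_C/p)^b$ is $(r,\eta)$-small and $\eta<1$, then $b\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by lifting generators, and smallness clearly passes to quotients.

Every ideal of $\cO_C$ is $(1,\theta)$-small for all $\theta>0$. By (1), every submodule of $\cO_C^r$ is $(r,\theta)$-small for all $\theta>0$. The same then holds for submodules of any $r$-generated module. Now let $M'\subset M$, and let $M_0\supset p^\eta M$ be $r$-generated. Then $p^\eta M'\subset M'\cap M_0$, and $M'\cap M_0$ is $(r,\eta)$-small. This gives (2).

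Over a valuation ring, a finitely generated submodule of an $r$-generated module is $r$-generated. Applying this to $p^\eta(\cO_C/p)^b\cong(\cO_C/p^{1-\eta})^b$ gives (3).
\end{proof}

The proof of the next result follows Scholze's proof of finiteness in \cite[\S5]{Sch13}. The additional point is Step~2: after tensoring with $\cO^+/p$, the infinitely many tame characters are locally approximated by finitely many.

\begin{proposition}\label{linear}
For every $i\ge0$, there is a constant $c_i$ such that $\dim\Hh^i(\Gamma_U,L)\le c_i\dim L$ for all finite $\FF_p[[\Gamma_U]]$-modules $L$.
\end{proposition}

\begin{proof}
By d\'evissage, we may assume that $L$ is simple. Since $X_1$ is aspherical, $\Hh^i(\Gamma_U,L)$ is a retract of $\Hh^i(X_1,L)$. So it suffices to bound the latter group.

\textit{Step 1. We choose covers of $X_1$.}
By \cite[Lem.~5.3, Lem.~5.6]{Sch13}, there are finite affinoid covers $\{S_j^{(m)}\}_j$ of $X_1$ for $0\le m\le i+1$, with $S_j^{(m+1)}\subset S_j^{(m)}$, which have the following property. Let $J$ be a nonempty set of indices, put $S_J^{(m)}=\bigcap_{j\in J}S_j^{(m)}$, and let $L'$ be an $\FF_p$-local system on $S_J^{(m)}$. Then the restriction map
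\[
\Hh^b(S_J^{(m)},L'\otimes\cO^+/p)\to\Hh^b(S_J^{(m+1)},L'\otimes\cO^+/p)
\]
has almost finitely generated image for all $b$.

The construction in \textit{loc.\ cit.} can be started from arbitrarily small affinoid neighborhoods of the points of the Berkovich space. By Proposition~\ref{rigid}, we may thus assume that the $\ZZ$-torsor $\DD_F^*/U\to Y_1$ splits over each $S_j^{(0)}$. We choose lifts $S_j^{(0)}\to\DD^*_F/U$.

The function $|t|$ is well defined on $\DD_F^*/U$, and $\varpi$ raises it to the $q$-th power. So we can choose the lifts, and a constant $R$, such that all the lifts land in the region
\[
\mathcal R=\{|p|^R\le|t|\le|p|\}\subset\DD^*_F/U .
\]
We also fix a rational number $\eta>0$ with $7(i+1)\eta<1$, and an integer $e_0\ge R/\eta$ prime to $p$. None of these choices depends on $L$.

\textit{Step 2. We approximate the tame characters.}
For $e$ prime to $p$, let $\kappa_e$ be the $\mu_e$-torsor over $\DD_F^*/U$ obtained by adjoining $t^{1/e}$, with the action of $U$ from Lemma~\ref{tame}. Decompose
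\[
\kappa_{e,*}\FF_p\otimes\cO^+/p=\bigoplus_{\gamma\in\frac1e\ZZ\cap[0,1)}\cL_\gamma ,
\]
where $\mu_e$ acts on $\cL_\gamma$ as it does on $t^\gamma$. The sheaf $\cL_\gamma$ does not depend on $e$. By Lemma~\ref{tame}, the pullback of $L$ to $\DD_F^*/U$ is trivialized by some $\kappa_e$. Hence the pullback of $L\otimes\cO^+/p$ is a direct sum of $\dim L$ sheaves of the form $\cL_\gamma$.

Given $\gamma$, choose $\gamma'\in\frac1{e_0}\ZZ\cap[0,1)$ with $|\gamma-\gamma'|\le\eta/R$. Let $e$ be a common denominator prime to $p$. Over $\mathcal R$, the functions $(p^\flat)^\eta\,t^{\pm(\gamma'-\gamma)}$ on the $e$-th Kummer cover of $\DD_F^*$ are bounded by $1$. An element $u\in U$ multiplies them by $(u(t)/t)^{\pm(\gamma'-\gamma)}$. This factor is congruent to $1$ modulo $t$, and hence modulo $p^\flat$.

So these functions descend to sections of $\cO^{\flat+}/p^\flat=\cO^+/p$ on $\kappa_e^{-1}(\mathcal R)$. Multiplication by them gives maps
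\[
\cL_\gamma\to\cL_{\gamma'}\to\cL_\gamma
\]
over $\mathcal R$ whose composition is $p^{2\eta}$.

\textit{Step 3. We bound the local restriction maps.}
For $b\le i$, let $I_\gamma$ be the image of $\Hh^b(S_J^{(m)},\cL_\gamma)\to\Hh^b(S_J^{(m+1)},\cL_\gamma)$, where $\cL_\gamma$ is pulled back along one of the chosen lifts. There are only finitely many possibilities for $(\gamma',J,m,b)$. By Step~1, there is therefore an $r_0$ such that all the modules $I_{\gamma'}$ are $(r_0,\eta)$-small.

By Step~2, multiplication by $p^{2\eta}$ on $I_\gamma$ factors through $I_{\gamma'}$. So every $I_\gamma$ is $(r_0,3\eta)$-small.

\textit{Step 4. End of proof.}
Put $H=\Hh^i(X_1,L\otimes\cO^+/p)$, and consider the \v Cech spectral sequences
\[
\mathrm E_1^{a,b}(m)=\bigoplus_{|J|=a+1}\Hh^b(S_J^{(m)},L\otimes\cO^+/p)\Longrightarrow\Hh^{a+b}(X_1,L\otimes\cO^+/p).
\]
By Step~3, for $a+b=i$ the image of $\mathrm E_1^{a,b}(m)\to\mathrm E_1^{a,b}(m+1)$ is $(r_1\dim L,3\eta)$-small, where $r_1$ does not depend on $L$.

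Let $\mathrm{Fil}^\bullet_m$ be the filtration on $H$ given by the $m$-th spectral sequence, and set
\[
K_a=\mathrm{Fil}^0_0\cap\mathrm{Fil}^1_1\cap\dots\cap\mathrm{Fil}^a_a .
\]
Then $K_0=H$ and $K_{i+1}=0$. The quotient $K_a/K_{a+1}$ embeds into
\[
\mathrm{Fil}^a_a/(\mathrm{Fil}^a_a\cap\mathrm{Fil}^{a+1}_{a+1})=\mathrm{im}\bigl(\mathrm E_\infty^{a,i-a}(a)\to\mathrm E_\infty^{a,i-a}(a+1)\bigr),
\]
which is a subquotient of the corresponding image on the $\mathrm E_1$-page. By Lemma~\ref{small}, the module $H$ is thus $\bigl((i+1)r_1\dim L,\,6(i+1)\eta\bigr)$-small.

The primitive comparison theorem \cite[Th.~5.1]{Sch13} states that $\Hh^i(X_1,L)\otimes\cO_C/p\to H$ is an almost isomorphism. Its source is therefore $\bigl((i+1)r_1\dim L,\,7(i+1)\eta\bigr)$-small. Lemma~\ref{small}(3) now gives $\dim\Hh^i(X_1,L)\le(i+1)r_1\dim L$.
\end{proof}

\subsection{Finite presentation}

We use Lubotzky's criterion \cite{Lub01}. A finitely generated profinite group $\Gamma$ is finitely presented if and only if there is a constant $c$ such that $\dim\Hh^2(\Gamma,L)\le c\dim L$ for all primes $\ell$ and all finite $\FF_\ell[[\Gamma]]$-modules $L$.

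\begin{proof}[Proof of Theorems~\ref{mainfp} and~\ref{mainduality}(1)]
Notation~\ref{covers} and Lemma~\ref{gammaU} give $\pi_1(X_1)\cong\Lambda\rtimes\Gamma_U$. This is an open normal subgroup of $\pi_1(X)$, and $\Lambda$ is finitely presented. Since finite presentation is stable under extensions, it remains to treat $\Gamma_U$.

The group $\Gal_F^{\mathrm t}$ is an extension of two torsion-free procyclic groups. So $\dim\Hh^2(\Gal^{\mathrm t}_F,L)\le\dim L$ for all primes $\ell$ and all finite $\FF_\ell[[\Gal_F^{\mathrm t}]]$-modules $L$.

\textit{Step 1. The group $\Gamma_U$ is finitely generated.}
Let $\overline P$ be the Frattini quotient of the pro-$p$ group $P$ from Lemma~\ref{tame}. For a simple $\FF_p[[\Gal_F^{\mathrm t}]]$-module $L$, the exact sequence
\[
\Hh^1(\Gamma_U,L)\to\Hom_{\Gal^{\mathrm t}_F}(\overline P,L)\to\Hh^2(\Gal_F^{\mathrm t},L)
\]
and Proposition~\ref{linear} show that the middle term has dimension at most $(c_1+1)\dim L$. We may take $c_1$ to be an integer. The bound says that the maximal semisimple quotient of $\overline P$ is a quotient of $\FF_p[[\Gal_F^{\mathrm t}]]^{c_1+1}$. By Nakayama's lemma, the module $\overline P$ is generated by $c_1+1$ elements.

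Let $\Gamma'\subset\Gamma_U$ be the closed subgroup generated by lifts of these elements and of two generators of $\Gal_F^{\mathrm t}$. Then $\Gamma'$ surjects onto $\Gal_F^{\mathrm t}$, and $\Gamma'\cap P$ surjects onto $\overline P$. Hence $\Gamma'\supset P$, and so $\Gamma'=\Gamma_U$.

\textit{Step 2. We verify Lubotzky's criterion.}
For $\ell=p$, the required bound is Proposition~\ref{linear}. For $\ell\ne p$, we have $\Hh^2(\Gamma_U,L)=\Hh^2(\Gal_F^{\mathrm t},L^P)$, which has dimension at most $\dim L$.
\end{proof}

\begin{remark}\label{limits}
The proof of Proposition~\ref{linear} depends on Lemma~\ref{tame}, which makes all simple mod $p$ representations tame. A general smooth proper space carries simple local systems with wild monodromy. For those, we have no substitute for Step~2, and nonsolvable covers would need a separate argument. So our method does not decide finite generation in general.
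\end{remark}

\begin{thebibliography}{AHLS26}

\bibitem[AHLS26]{AHLS26} P.~Achinger, K.~H\"ubner, M.~Lara, and J.~Stix, \emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601, 2026.

\bibitem[AOS21]{AOS21} G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021).

\bibitem[ESS23]{ESS23} H.~Esnault, V.~Srinivas, and J.~Stix, \emph{An obstruction to lifting to characteristic $0$}, Algebr. Geom. \textbf{10} (2023).

\bibitem[FF18]{FF18} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FS21]{FS21} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459, 2021.

\bibitem[Hub96]{Hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

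\bibitem[Ino74]{Ino74} M.~Inoue, \emph{On surfaces of class $\mathrm{VII}_0$}, Invent. Math. \textbf{24} (1974).

\bibitem[LRZ24]{LRZ24} S.~Li, E.~Reinecke, and B.~Zavyalov, \emph{Relative Poincar\'e duality in nonarchimedean geometry}, preprint, 2024.

\bibitem[Lub01]{Lub01} A.~Lubotzky, \emph{Pro-finite presentations}, J. Algebra \textbf{242} (2001).

\bibitem[Man22]{Man22} L.~Mann, \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}, arXiv:2206.02022, 2022.

\bibitem[Mes72]{Mes72} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Sch13]{Sch13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343, 2017.

\bibitem[Sma67]{Sma67} S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967).

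\bibitem[SW13]{SW13} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, Princeton University Press, 2020.

\bibitem[Wei17]{Wei17} J.~Weinstein, \emph{$\Gal(\overline{\QQ}_p/\QQ_p)$ as a geometric fundamental group}, Int. Math. Res. Not. (2017); arXiv:1404.7192.

\bibitem[Win83]{Win83} J.-P.~Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem[Zav25]{Zav25} B.~Zavyalov, \emph{Mod-$p$ Poincar\'e duality in $p$-adic analytic geometry}, Ann. of Math. \textbf{201} (2025).

\end{thebibliography}
\end{document}
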